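\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Positive-rate dynamics on the lattice]{Positive-rate dynamics on the lattice:\\ counterexamples to Liggett's Gibbsianness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liggett conjectured that every translation-invariant finite-range interacting particle system with strictly positive rates has a stationary Gibbs measure. We show that this fails in every dimension. Using the dissipation of relative entropy, we prove that any such system with two translation-invariant stationary measures becomes a counterexample once each site records whether its latest update was pure noise. For $d\ge2$ we also give a counterexample that has two spin values and is attractive and exponentially ergodic, namely a noisy voter model. In $d=2$ the conclusion persists on an open set of rates. This second result rests on a semi-explicit formula for the local densities of the stationary measure, in which a hard-hexagon phase transition is hidden.
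\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gibbs measures on $\Z^d$ describe spin systems in thermal equilibrium \cite{Geo11}. They are the reversible measures of stochastic Ising models, and the free energy decreases along these dynamics. This explains why all translation-invariant stationary measures of such models are Gibbs \cite{Hol71}, and why translation invariance is not needed for $d\le2$ \cite{HS77}. Without detailed balance, no Hamiltonian is given in advance. One may still hope that the stationary state supplies one, so that the equilibrium formalism applies after all. In this work we show that this hope can fail even when all transition rates are strictly positive.

\subsection{Stationary states and free-energy dissipation}

We study the following conjecture from \cite[p.~224]{Lig85}, in the form in which it is discussed by van Enter, Fern\'andez and Sokal \cite{EFS93}.

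\medskip
\noindent\textbf{Conjecture (Liggett).} \emph{If the rates of an interacting particle system are translation invariant, of finite range and strictly positive, then one of its stationary measures is a Gibbs measure.}
\medskip

Much would follow from it. K\"unsch \cite{Kun84} showed that if one translation-invariant stationary measure is Gibbs, then all of them are Gibbs for the same potential. The corresponding free energy also controls the long-time behavior \cite{JK19,JK23}. For the strong consequences of a stationary product measure, see \cite{MT26}.

The conjecture holds for sufficiently small perturbations of independent spin flips \cite{MN02}; see \cite{LMS90} for discrete time. The authors of \cite{EFS93} suspected that it is false in general and proposed Toom's model as a candidate. The rigorous examples of non-Gibbsian stationary states of local dynamics that we know of have degenerate rates. They include the voter model \cite{LS88} and cellular automata with one-sided noise \cite{FT03}. For $d=1$, the non-ergodic system of G\'acs \cite{Gac01} combined with K\"unsch's theorem excludes potentials of short range. It does not exclude general potentials, since these can have phase transitions in one dimension. With positive rates, loss of the Gibbs property is known at finite times \cite{EFHR02}, but in those examples the stationary measure is Gibbs.

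\subsection{Contributions of this work}

We disprove the conjecture in every dimension $d\ge1$, with no assumption on the decay of the potential beyond absolute summability. For $d\ge2$ we do so within the class of two-state attractive systems, and for arbitrarily weak coupling in the sense of the Dobrushin--Liggett ergodicity criterion.

Our approach is related to the work of Jahnel, K\"oppl, Steenbeck and Zass \cite{JKSZ26} on birth-and-death processes in the continuum. They observe the true infinite-volume process through a finite window, instead of approximating it by a finite system. They obtain its local densities from the graphical representation, and they identify the derivative of the local relative entropy with a Fisher information up to boundary terms. Our formula for the local densities resembles the first step, and our entropy computation follows the form of the second. This computation shows that a stationary Gibbs measure would impose its conditional probabilities on all translation-invariant stationary measures, and we construct systems in which two phases cannot share them. The local densities, which in \cite{JKSZ26} are shown to be regular in time, are shown here to be irregular in space.

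Two further ideas are classical. Proving non-Gibbsianness through a phase transition in variables that have been summed out goes back to Griffiths, Pearce and Israel and is developed in \cite{EFS93}; see \cite{Bal10} for random colorings of random partitions. Our Peierls argument uses Dobrushin's shift of the interior of a contour \cite{Dob68}.

\subsection{Outline of the paper}

Section~\ref{sec:setting} contains the setting and the results, and Section~\ref{sec:outlook} lists what remains open. In Section~\ref{sec:strategy} we reduce the results to four statements. The two that concern systems with several phases are proved in Sections~\ref{sec:entropy} and~\ref{sec:flags}. The two that concern the noisy voter model are proved in Sections~\ref{sec:densities} and~\ref{sec:peierls}.

\section{Setting and main results}\label{sec:setting}

\subsection{Lattice formalism}

Let $\Sp$ be a finite set and give $\Omega=\Sp^{\Z^d}$ the product topology. Distances in $\Z^d$ are taken in the supremum norm. We write $\eta^{x,s}$ for the configuration $\eta$ with its spin at $x$ replaced by $s$, and $\mu_\Lambda$ for the marginal of $\mu$ on $\Lambda$. A function is \emph{local} if it depends on finitely many spins.

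\subsection{Gibbs measures}

We call a specification $\gamma=(\gamma_\Lambda)_{\Lambda\Subset\Z^d}$ \emph{Gibbsian} if all the maps $\eta\mapsto\gamma_\Lambda(\xi_\Lambda\,|\,\eta)$ are continuous and strictly positive. A probability measure is a \emph{Gibbs measure} for $\gamma$ if, for every finite $\Lambda$, its conditional law in $\Lambda$ given the spins outside $\Lambda$ is $\gamma_\Lambda$. Every absolutely summable potential defines a Gibbsian specification. We use the standard fact that, for Gibbsian $\gamma$, it suffices to check the Gibbs property for singletons $\Lambda$ \cite[Theorem~1.33]{Geo11}.

\subsection{Dynamics}

By a \emph{positive-rate system} we mean the Markov process with generator
\[
(\LL f)(\eta)=\sum_{x\in\Z^d}\sum_{s\in\Sp}p_x(s\,|\,\eta)\big(f(\eta^{x,s})-f(\eta)\big).
\]
Here $p_x(\cdot\,|\,\eta)$ is a strictly positive probability vector. It is translation covariant and depends only on the spins within some distance $r\ge1$ of $x$. Up to a linear change of time, these are all the translation-invariant finite-range systems with single-site transitions of strictly positive rates. The semigroup is denoted by $(T_t)_{t\ge0}$.

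\begin{definition}[Flagged system]
Given a positive-rate system, fix $0<\kappa<\min p$. Its \emph{flagged version} is the positive-rate system with local states $(s,f)\in\Sp\times\{0,1\}$ and kernel
\[
\widetilde p_x\big((s,1)\,|\,\widetilde\eta\big)=\kappa,\qquad
\widetilde p_x\big((s,0)\,|\,\widetilde\eta\big)=p_x(s\,|\,\eta)-\kappa,
\]
where $\eta$ is the first component of $\widetilde\eta$. We call $s$ the \emph{spin} and $f$ the \emph{flag}.
\end{definition}

The spins of the flagged version follow the original dynamics. The flag only records whether the latest update ignored the configuration.

Our second example is a noisy voter model \cite{GM95} on $\{0,1\}^{\Z^2}$. Put
\[
h_1=(1,0),\qquad h_2=(0,1),\qquad h_3=(-1,-1),\qquad H=\{h_1,h_2,h_3\}.
\]
For $\lambda\in(0,1)$ and $q=\lambda^{8/5}$, the spin at $x$ flips at rate
\[
c_\lambda(x,\eta)=(1-\lambda)\big[q(1-\eta_x)+(1-q)\eta_x\big]
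+\frac\lambda3\sum_{i=1}^3\one\{\eta_{x+h_i}\ne\eta_x\}.
\]
That is, at rate one a site either copies one of three neighbors, with probability $\lambda$, or draws a new Bernoulli$(q)$ spin. This system is attractive and has strictly positive rates.

\subsection{Main results}

\begin{theorem}[Several phases]\label{thm:flag}
Suppose that a positive-rate system has two distinct translation-invariant stationary measures. Then no stationary measure of its flagged version is a Gibbs measure for a translation-invariant Gibbsian specification.
\end{theorem}

\begin{corollary}\label{cor:all}
Liggett's conjecture is false in every dimension $d\ge1$.
\end{corollary}

\begin{proof}
For $d\ge2$, apply Theorem~\ref{thm:flag} to the heat-bath dynamics of the Ising model at low temperature. This gives a nearest-neighbor counterexample with four local states.

For $d=1$ we use the continuous-time theorem of G\'acs \cite{Gac01}. It provides a positive-rate system on $\Z$, a set $\Sp_0\subset\Sp$ and two initial configurations such that, for all $x$ and $t$, the probability that the spin at $(x,t)$ lies in $\Sp_0$ is at least $2/3$ for the first and at most $1/3$ for the second. Averaging over space and time yields two distinct translation-invariant stationary measures.
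\end{proof}

The next result shows that neither a phase transition nor additional spin values are needed when $d\ge2$.

\begin{theorem}[Two states and a unique phase]\label{thm:voter}
Let $d=2$, $r\ge1$ and $K=(2r+1)^2$. There is $\lambda_0(r)>0$ such that the following holds for $0<\lambda<\lambda_0$ and $\eps=\lambda^{K+2}$. Let $c$ be any translation-invariant flip rate of range $r$ with
\[
c_\lambda\le c\le c_\lambda+\eps.
\]
Then the system with rates $c$ is exponentially ergodic, and its stationary measure $\mu$ is not a Gibbs measure for any Gibbsian specification, translation invariant or not.

For $d\ge3$, the same conclusion holds for independent copies of this system in the planes $\Z^2\times\{y\}$, $y\in\Z^{d-2}$.
\end{theorem}

In particular, the planar counterexamples have non-empty interior among the rates of range $r$. Moreover, no Hamiltonian has a free energy that decreases along these dynamics. To state this, let $\mathscr I(\cdot\,|\,\nu)$ denote the specific relative entropy.

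\begin{corollary}\label{cor:lyap}
In the setting of Theorem~\ref{thm:voter}, let $\nu$ be a translation-invariant Gibbs measure for a translation-invariant absolutely summable potential. Then
\[
\liminf_{t\to\infty}\mathscr I(\nu T_t\,|\,\nu)>0=\mathscr I(\nu\,|\,\nu).
\]
\end{corollary}

\begin{proof}
On translation-invariant measures, $\mathscr I(\cdot\,|\,\nu)$ is lower semicontinuous and vanishes only at the Gibbs measures for the potential \cite[Chapter~15]{Geo11}. Since $\nu T_t\to\mu$, the lower limit is at least $\mathscr I(\mu\,|\,\nu)>0$.
\end{proof}

\section{Outlook}\label{sec:outlook}

Our results leave the following questions open.
\begin{itemize}
\item We do not decide whether the stationary measures of Toom's model with small two-sided noise are Gibbs. Theorem~\ref{thm:flag} covers only flagged versions of such models.
\item Our one-dimensional counterexample has a large state space. We do not construct one with two states.
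\item The exponent $8/5$ in $q=\lambda^{8/5}$ is chosen for convenience. It would be interesting to determine the set of pairs $(\lambda,q)$ for which the noisy voter model has a stationary Gibbs measure.
\end{itemize}

\section{Proof strategy}\label{sec:strategy}

\subsection{Systems with several phases}

The first ingredient is essentially the theorem of K\"unsch \cite{Kun84}. We prove it in Section~\ref{sec:entropy}, because we need a version in which $\nu$ may fail to be translation invariant and $\gamma$ is merely continuous.

\begin{proposition}\label{prop:entropy}
Suppose that a positive-rate system has a stationary measure $\nu$ that is Gibbs for a translation-invariant Gibbsian specification $\gamma$. Then every translation-invariant stationary measure is Gibbs for $\gamma$.
\end{proposition}

For finite sets $\Delta\subset\Lambda$, let $F_{\Delta,\Lambda}$ be the event that all flags in $\Lambda\setminus\Delta$ equal $1$. The second ingredient says that this event hides the phase from an observer in $\Lambda\setminus\Delta$, but does not change the phase.

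\begin{lemma}\label{lem:flags}
Let $\widetilde\mu$ be a stationary measure of a flagged system.
\begin{enumerate}
\item Under $\widetilde\mu(\cdot\,|\,F_{\Delta,\Lambda})$, the spins in $\Lambda\setminus\Delta$ are independent and uniformly distributed.
\item For every local function $f$,
\[
\lim_{\Delta\uparrow\Z^d}\ \sup_{\Lambda\supset\Delta}\big|\widetilde\mu[f\,|\,F_{\Delta,\Lambda}]-\widetilde\mu[f]\big|=0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
Let $\mu_1\ne\mu_2$ be translation invariant and stationary for the original system. Start the flagged system with spins distributed as $\mu_i$ and all flags $0$. A limit point of the time averages is a translation-invariant stationary measure $\widetilde\mu_i$ with spin marginal $\mu_i$. Choose a local $f$ with $\widetilde\mu_1[f]\ne\widetilde\mu_2[f]$.

Suppose that some stationary measure is Gibbs for a translation-invariant Gibbsian $\gamma$. By Proposition~\ref{prop:entropy}, so are $\widetilde\mu_1$ and $\widetilde\mu_2$. Since $F_{\Delta,\Lambda}$ does not depend on the sites in $\Delta$,
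\[
\widetilde\mu_i[f\,|\,F_{\Delta,\Lambda}]=\widetilde\mu_i[\gamma_\Delta f\,|\,F_{\Delta,\Lambda}].
\]
The function $\gamma_\Delta f$ is continuous and depends only on the configuration outside $\Delta$. By Lemma~\ref{lem:flags}(1), the two conditional measures agree on $\Lambda\setminus\Delta$. Hence, for every fixed $\Delta$,
\[
\lim_{\Lambda\uparrow\Z^d}\big(\widetilde\mu_1[f\,|\,F_{\Delta,\Lambda}]-\widetilde\mu_2[f\,|\,F_{\Delta,\Lambda}]\big)=0.
\]
For large $\Delta$ this contradicts Lemma~\ref{lem:flags}(2).
\end{proof}

\subsection{The noisy voter model}

For $k\in\{0,1,2\}$ let
\[
L_k=\{x\in\Z^2: x_1+x_2\equiv k \bmod 3\}.
\]
Note that $H\subset L_1$ and $h_1+h_2+h_3=0$. For $v\in L_1$, we call $v-H\subset L_0$ the \emph{tile} of $v$ and $S_v=\{v\}\cup(v-H)$ its \emph{star}. The set $L_1$ is the union of the three cosets
\[
V_a=(1,0)+a(1,-1)+3\Z^2,\qquad a\in\{0,1,2\}.
\]
For each $a$, the tiles of the points of $V_a$ partition $L_0$.

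We will show that the conditional probabilities of $\mu$ are discontinuous at $\one_{L_0}$. The reason is as follows. Three ones on a tile can be produced independently, with probability of order $q^3$, or copied from a common ancestor that has since been reset, with probability of order $\lambda^3q$. The second option is more likely. Given $\one_{L_0}$, the ancestors therefore form a close packing of tiles, as in the hard-hexagon model \cite{Bax80}, and they must choose one of the three cosets.

To make this precise, let $A\subset L_0$ be finite and let $\Lambda\supset A\cup(A+H)$ be finite. A \emph{polymer} is a finite subset of $\Z^2$ that meets $\Lambda$. The \emph{ground polymers} for $A$ are the singletons $\{x\}$ with $x\in\Lambda\setminus A$ and the stars $S_v$ with $v-H\subset A$. All other polymers are \emph{defects}. A set is \emph{$r$-connected} if it is connected by steps of length at most $r$.

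\begin{proposition}[Local densities]\label{prop:density}
Let $c$ be as in Theorem~\ref{thm:voter}, with $\lambda$ small, and let $\mu$ be its stationary measure. There are constants $u_0,u_1>0$, independent of $A$ and $\Lambda$, and weights $w_A(X)\ge0$ such that
\begin{equation}\label{eq:density}
\mu(\eta=\one_A\text{ on }\Lambda)=u_1^{|A|}u_0^{|\Lambda\setminus A|}Z(A),
\qquad Z(A)=\sum_\sigma\prod_{X\in\sigma}w_A(X).
\end{equation}
The sum runs over all families $\sigma$ of disjoint polymers that cover $\Lambda$. Moreover:
\begin{enumerate}
\item $w_A(X)$ depends only on the triple $(X,X\cap\Lambda,X\cap A)$, up to translations;
\item ground polymers have weight $1$;
\item a defect $X$ has weight $0$ unless it is $r$-connected, and $w_A(X)\le\delta^{|X|}$, where $\delta=\delta(\lambda,r)\to0$ as $\lambda\to0$.
\end{enumerate}
\end{proposition}

We select a coset through the shape of $A$ and detect it by removing one tile. Let $v_*=(1,0)\in V_0$ and $T=v_*-H$. For $\ell\ge10$ and $b\in\{0,1\}$ put
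\begin{equation}\label{eq:A}
Q=[-\ell,\ell]^2,\qquad A=\bigcup_{v\in V_b\cap Q}(v-H),\qquad \Lambda=[-\ell-2,\ell+2]^2.
\end{equation}
For both values of $b$, the set $A$ agrees with $L_0$ on $[-\ell+1,\ell-1]^2$.

\begin{proposition}[Hidden phase transition]\label{prop:hidden}
If $\lambda$ is small enough, then for all $\ell\ge10$,
\[
\frac{Z(A\setminus T)}{Z(A)}\ge\frac78\quad\text{if }b=0,
\qquad
\frac{Z(A\setminus T)}{Z(A)}\le\frac14\quad\text{if }b=1.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:voter}]
Let $\eta^y$ denote $\eta$ flipped at $y$. For small $\lambda$,
\[
\sum_{y\ne x}\sup_\eta|c(x,\eta)-c(x,\eta^y)|\le\lambda+K\eps<1\le\inf_\eta\big[c(x,\eta)+c(x,\eta^x)\big].
\]
This is the criterion for exponential ergodicity in \cite[Theorem~I.4.1]{Lig85}.

By \eqref{eq:density},
\begin{equation}\label{eq:ratio}
\frac{\mu(\eta_T\equiv0\,|\,\eta=\one_A\text{ on }\Lambda\setminus T)}
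{\mu(\eta_T\equiv1\,|\,\eta=\one_A\text{ on }\Lambda\setminus T)}
=\Big(\frac{u_0}{u_1}\Big)^3\frac{Z(A\setminus T)}{Z(A)}.
\end{equation}
Suppose that $\mu$ is Gibbs for a Gibbsian $\gamma$. The numerator and the denominator on the left are then averages of $\gamma_T(0\,|\,\cdot)$ and $\gamma_T(1\,|\,\cdot)$ over configurations that agree with $\one_{L_0}$ on $[-\ell+1,\ell-1]^2\setminus T$. As $\ell\to\infty$, the ratio therefore converges to $\gamma_T(0\,|\,\one_{L_0})/\gamma_T(1\,|\,\one_{L_0})$ for both values of $b$. This contradicts Proposition~\ref{prop:hidden}.

For $d\ge3$ the ergodicity criterion is unchanged, and the stationary measure is a product of copies of $\mu$. Conditioning in addition on zeros in the other planes of a large box does not change \eqref{eq:ratio}, so the same argument applies.
\end{proof}

\section{Entropy dissipation}\label{sec:entropy}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
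Let $\mu$ be translation invariant and stationary. Since the rates are positive, $\mu$ and $\nu$ charge every cylinder. Let $\Lambda=[-n,n]^d$ and $\Lambda^\circ=[-n+r,n-r]^d$, and put
\[
g=\frac{d\mu_\Lambda}{d\nu_\Lambda},\qquad g^{x,s}(\eta)=g(\eta^{x,s}),\qquad \varphi(u)=u-1-\log u\ge(\sqrt u-1)^2.
\]
Constants $C$ do not depend on $n$. The single-site conditional probabilities of $\nu_\Lambda$ are at least $\min\gamma_{\{0\}}>0$. Hence
\begin{equation}\label{eq:bounded}
\mu[g^{x,s}/g]=\nu[g^{x,s}]\le C.
\end{equation}

\medskip\noindent
\textit{1. The Fisher information is of boundary order.}
The derivative at $t=0$ of the relative entropy of $(\mu T_t)_\Lambda$ with respect to $\nu_\Lambda$ is $\mu[\LL\log g]$, and it vanishes because $\mu$ is stationary. We also have $\nu[\LL g]=0$. Subtracting,
\[
0=\sum_{x\in\Lambda}\sum_{s\in\Sp}\Big(\nu\big[p_x(s\,|\,\cdot)(g^{x,s}-g)\big]-\mu\big[p_x(s\,|\,\cdot)\log(g^{x,s}/g)\big]\Big).
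\]
For $x\in\Lambda^\circ$ the kernel $p_x$ depends only on spins in $\Lambda$, so the summand equals $\mu[p_x(s\,|\,\cdot)\varphi(g^{x,s}/g)]$. For the other sites it is at least $-1-C$, by $\log u\le u$ and \eqref{eq:bounded}. Therefore
\[
\sum_{x\in\Lambda^\circ}\sum_{s\in\Sp}\mu\big[p_x(s\,|\,\cdot)\,\varphi(g^{x,s}/g)\big]\le Cn^{d-1}.
\]

\medskip\noindent
\textit{2. Identification of the conditional probabilities.}
Since $p$ is bounded below, for large $n$ there is a site $x=x_n\in[-n/2,n/2]^d$ with $\sum_s\mu[\varphi(g^{x,s}/g)]\le C/n$. The Cauchy--Schwarz inequality and \eqref{eq:bounded} give
\[
\nu[|g^{x,s}-g|]=\mu[|g^{x,s}/g-1|]\le Cn^{-1/2}.
\]
Let $\zeta$ range over the configurations in $\Lambda\setminus\{x\}$. Then $\mu(\zeta)/\nu(\zeta)=\sum_{s'}\nu(s'\,|\,\zeta)g(s',\zeta)$, so that
\[
\sum_\zeta\big|\mu(s,\zeta)-\mu(\zeta)\nu(s\,|\,\zeta)\big|
=\sum_\zeta\nu(s,\zeta)\Big|g(s,\zeta)-\frac{\mu(\zeta)}{\nu(\zeta)}\Big|
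\le\nu[|g^{x,s}-g|].
\]
By continuity and translation invariance of $\gamma$, the difference between $\nu(s\,|\,\zeta)$ and $\gamma_{\{x\}}(s\,|\,\eta)$ tends to zero, uniformly in $\zeta$ and in $\eta$ extending $\zeta$. Now translate $x_n$ to the origin, using the invariance of $\mu$, and let $n\to\infty$. We obtain
\[
\mu[f\,\one\{\eta_0=s\}]=\mu[f\,\gamma_{\{0\}}(s\,|\,\cdot)]
\]
for every local $f$ that does not depend on $\eta_0$. Thus $\mu$ is Gibbs for $\gamma$.
\end{proof}

\section{Conditioning on the flags}\label{sec:flags}

\begin{proof}[Proof of Lemma~\ref{lem:flags}]
Attach to each site a rate-one Poisson process of \emph{marks} with independent labels. For each $s\in\Sp$, with probability $\kappa$ the label is a \emph{reset}, which writes $(s,1)$. Otherwise the label is a uniform random variable, used to write $(s,0)$ with probability $(p_x(s\,|\,\eta)-\kappa)/(1-\kappa|\Sp|)$. Start the process at time $-t$ from $\widetilde\mu$, independently of the marks, so that its law at time $0$ is $\widetilde\mu$.

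Let $G_t$ be the event that every site of $\Lambda\setminus\Delta$ has a mark in $(-t,0]$. On $G_t$, the event $F_{\Delta,\Lambda}$ occurs at time $0$ exactly when the last labels at these sites are resets. Define a \emph{modified process} by replacing those last labels with resets to independent uniform values. The labels are independent of each other, of the times and of the initial state. Hence the law of the process given $F_{\Delta,\Lambda}\cap G_t$ is the law of the modified process given $G_t$. Since $\mathbb P(G_t)\to1$ as $t\to\infty$, this proves (1).

For (2), let $f$ depend on the finite set $W\subset\Delta$. It suffices to bound, uniformly in $t$ and $\Lambda$, the probability that the two processes differ on $W$ at time $0$. If they do, then for some $y\notin\Delta$ there is a time-ordered chain of marks that starts with the last mark at $y$, ends in $W$, and makes steps of length at most $r$. This chain has at least $k=\lceil\operatorname{dist}(y,W)/r\rceil$ marks.

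Put $K=(2r+1)^d$ and $\tau=k/(2eK)$. The probability that $y$ has no mark in $(-\tau,0]$ is $e^{-\tau}$. The expected number of chains of $k$ marks in $(-\tau,0]$ that end in $W$ is at most $|W|(K\tau)^k/k!\le|W|2^{-k}$. The bound $e^{-\tau}+|W|2^{-k}$ is summable over $y\in\Z^d$, so its sum over $y\notin\Delta$ vanishes as $\Delta\uparrow\Z^d$.
\end{proof}

\section{Density properties of the noisy voter model}\label{sec:densities}

In this section we prove Proposition~\ref{prop:density}. From now on, constants $C$ may depend on $r$, but not on $\lambda$, $A$ or $\Lambda$.

\subsection{Graphical representation}

Attach to each $x\in\Z^2$ a Poisson process of marks on the whole time axis, of rate $1+\eps$, with independent labels of the following kinds.
\begin{itemize}
\item A \emph{copy} of type $i\in\{1,2,3\}$ has probability $\lambda/(3(1+\eps))$ and sets $\eta_x=\eta_{x+h_i}$.
\item A \emph{reset} to $1$ has probability $(1-\lambda)q/(1+\eps)$. A reset to $0$ has probability $u_0:=(1-\lambda)(1-q)/(1+\eps)$.
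\item An \emph{extra} mark has probability $\eps/(1+\eps)$. It carries a uniform variable $U\in[0,1]$ and flips $\eta_x$ if $\eps U<c(x,\eta)-c_\lambda(x,\eta)$.
\end{itemize}
These rules produce the rates $c$. The \emph{parent} of a copy of type $i$ at $x$ is the latest earlier mark at $x+h_i$. The parents of an extra mark at $x$ are the latest earlier marks at the $K$ sites within distance $r$ of $x$. Resets have no parents.

If we explore marks one at a time, passing from marks to their parents, then the labels of the newly found marks are independent and identically distributed. The mean number of parents is at most $\lambda+K\eps<1$, so every mark has finitely many ancestors. The spin written by a mark, which we call its \emph{value}, is therefore determined by the marks. This defines a stationary version of the process. In particular, if $\eta_x$ is the value of the last mark at $x$ before time $0$, then $\eta$ has law $\mu$.

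\subsection{The polymer representation}

Let $R_x$ be the set of sites carrying the last mark at $x$ or one of its ancestors. For a polymer $X$, let $E(X)$ be the event that
\begin{itemize}
\item the sets $R_x$, $x\in X\cap\Lambda$, have union $X$ and a connected intersection graph, and
\item $\eta=\one_A$ on $X\cap\Lambda$.
\end{itemize}
This event depends only on the marks at sites of $X$. Grouping the sets $R_x$, $x\in\Lambda$, into connected components shows that $\{\eta=\one_A\text{ on }\Lambda\}$ is the disjoint union of the events $\bigcap_{X\in\sigma}E(X)$, with $\sigma$ as in \eqref{eq:density}. By independence,
\[
\mu(\eta=\one_A\text{ on }\Lambda)=\sum_\sigma\prod_{X\in\sigma}\mathbb P(E(X)).
\]

For $x\in\Lambda\setminus A$ we have $\mathbb P(E(\{x\}))=u_0$. All ground stars have the same probability $\mathbb P(E(S_v))$, and we define $u_1$ by $u_1^3u_0=\mathbb P(E(S_v))$. Put
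\[
w_A(X)=\mathbb P(E(X))\,u_1^{-|X\cap A|}\,u_0^{-|(X\cap\Lambda)\setminus A|}.
\]
This gives \eqref{eq:density} together with properties (1) and (2).

To bound $u_1$ from below, note that $E(S_v)$ occurs if all of the following hold:
\begin{itemize}
\item for each $i$, the last mark at $v-h_i$ lies in $(-2,-1]$ and is a copy of type $i$;
\item the last mark at $v$ lies in $(-1,0]$ and is a reset to $0$;
\item the site $v$ has no mark in $(-2,-1]$, and its last mark before time $-2$ is a reset to $1$.
\end{itemize}
Hence, for small $\lambda$,
\begin{equation}\label{eq:u}
u_1\ge C^{-1}(\lambda^3q)^{1/3}=C^{-1}\lambda^{23/15},\qquad u_0\ge\tfrac12.
\end{equation}

\subsection{The weight of a defect}

Fix an outcome in $E(X)$, and explore the last marks at the sites of $X\cap\Lambda$ together with all their ancestors. From each explored mark, follow copies to their parents until a mark is reached that is not a copy. We call this mark a \emph{root}. The explored marks with a given root form a \emph{block}, and they all have the same value.

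For a block $B$, let $N_B$ be the number of its marks. A \emph{leaf} of $B$ is a site of $X\cap A$ whose last mark belongs to $B$. Let $n_B$ be the number of leaves. We call $B$ \emph{star-shaped} if it consists of a root at some $v\in L_1$ and of the last marks at the three sites of $v-H\subset A$, each having the root as its parent.

\begin{lemma}\label{lem:block}
Let $n_B\ge1$ and put $E_B=(N_B-1)+\frac85-\frac{23}{15}n_B$. If $B$ is star-shaped, then $E_B=0$. Otherwise $E_B\ge N_B/120$.
\end{lemma}

\begin{proof}
Write $N=N_B$ and $n=n_B$. For a leaf $x$, let $m_0(x)$ be its last mark. Let $m_1(x)$ and $m_2(x)$ be the next two marks on the way to the root, if they exist. The mark $m_j(x)$ lies at a site of $L_j$.

Let $k$ be the number of leaves for which $m_2(x)$ does not exist. Group the other $n-k$ leaves according to $m_2(x)$. Consider a group whose mark $m_2$ lies at $y$, and suppose that $j$ different marks $m_1(x)$ occur in it. These marks lie in $y-H$. Each tile has three sites, the tiles of any two points of $y-H$ intersect, and $|H+H|=6$. The group therefore has at most $3$, $5$ or $6$ leaves according as $j=1$, $j=2$ or $j\ge3$. In each case,
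\[
j+1\ge\tfrac35\cdot(\text{number of leaves in the group}).
\]
Different groups use different marks $m_1$ and $m_2$. Together with the marks $m_0(x)$, we have thus found at least $n+\frac35(n-k)$ marks of $B$.

If the root equals $m_1(x)$ for some leaf $x$, then $k\le3$ and the root has not yet been counted, so $N\ge\frac85n-\frac45$. Otherwise $k\le1$, so $N\ge\frac85n-\frac35$. In both cases
\begin{equation}\label{eq:n}
n\le\tfrac58\big(N+\tfrac45\big),\qquad\text{and hence}\qquad E_B\ge\frac{N-4}{24}.
\end{equation}
This proves the claim for $N\ge5$. For $N=1,2,3,4$, the bound \eqref{eq:n} gives $n\le1,1,2,3$, respectively. Unless $(N,n)=(4,3)$, it follows that $E_B\ge1/15\ge N/120$. If $(N,n)=(4,3)$, then $E_B=0$, and the count above forces the first case with $k=3$. So $B$ is star-shaped.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
It remains to prove (3). A defect with one site is a point of $A$. By \eqref{eq:u}, its weight is at most $q/u_1\le C\lambda^{1/15}$.

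Let $X$ be a defect with $|X|\ge2$, and put $n=|X\cap A|$. For an outcome in $E(X)$, let $N$ be the number of explored marks. Let $J$, $m$ and $g$ be the numbers of copies, resets to $1$ and extra marks among them. Join the site of every explored mark to the sites of its parents. This gives a connected graph on $X$ with at most $J+Kg$ edges, each of length at most $r$. Thus $X$ is $r$-connected, and
\[
|X|\le1+J+Kg,\qquad N\le|X|+J+Kg.
\]

Define
\[
Y=Kg+\sum_{B\text{ not star-shaped}}(N_B-1).
\]
At most $Y$ edges do not come from the copies in star-shaped blocks. Different star-shaped blocks occupy disjoint ground stars. Since $X$ is neither a singleton nor a ground star, connectedness implies that $Y\ge1$ and that each of these stars contains an endpoint of one of the other edges. There are therefore at most $2Y$ star-shaped blocks, and
\begin{equation}\label{eq:sizes}
J+Kg\le7Y,\qquad |X|\le8Y,\qquad N\le15Y.
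\end{equation}

A block with a leaf has value $1$, so its root is a reset to $1$ or an extra mark. Lemma~\ref{lem:block} now yields
\begin{equation}\label{eq:exponent}
J+\tfrac85m+(K+2)g-\tfrac{23}{15}n
\ \ge\ Kg+\sum_{n_B=0}(N_B-1)+\sum_{n_B\ge1}E_B\ \ge\ \frac Y{120}.
\end{equation}

The explored labels are independent. The probability that the exploration produces a given quadruple $(N,J,m,g)$ is therefore at most
\[
4^N\lambda^Jq^m\eps^g=4^N\lambda^{J+\frac85m+(K+2)g}.
\]
By \eqref{eq:sizes}, at most $(15Y+1)^4$ quadruples occur with a given value of $Y$. Combining \eqref{eq:u}, \eqref{eq:sizes} and \eqref{eq:exponent}, we obtain
\[
w_A(X)\le\sum_{Y\ge|X|/8}\big(C\lambda^{1/120}\big)^Y.
\]
This is at most $\delta^{|X|}$, with $\delta\to0$ as $\lambda\to0$.
\end{proof}

\section{The hidden phase transition}\label{sec:peierls}

In this section we prove Proposition~\ref{prop:hidden}. Let $Q$, $A$ and $\Lambda$ be as in \eqref{eq:A}, and let $A'$ be either $A$ or $A\setminus T$. A \emph{configuration for $A'$} is a family $\sigma$ that contributes a positive weight to $Z(A')$.

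\subsection{Phases and contours}

The \emph{centers} of $\sigma$ are the points $v$ for which $S_v$ is a ground polymer of $\sigma$, together with the \emph{virtual centers} $v\in V_b\setminus Q$. A site of $L_0$ is \emph{covered} if it lies in the tile of a center. The virtual centers cover exactly $L_0\setminus A$, and no site is covered twice.

Let $D$ be the union of the defects of $\sigma$, with $T$ added if $A'=A\setminus T$. Then every site of $L_0\setminus D$ is covered.

A configuration is determined by its defects. Indeed, a finite set has at most one partition into tiles, since its lexicographically first site determines the tile containing it. Conversely, a finite family of disjoint defects for $A$ of positive weight and a set of centers in $L_1$ define a configuration for $A$ as soon as the following hold:
\begin{enumerate}
\item[(a)] all virtual centers are present;
\item[(b)] no site is covered twice;
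\item[(c)] every site of $A$ is covered or lies in a defect;
\item[(d)] the stars of the non-virtual centers avoid the defects.
\end{enumerate}

\begin{lemma}[Rigidity]\label{lem:rigid}
Suppose that all sites of $L_0$ within distance $20$ of $x$ are covered. Then there is $a\in\{0,1,2\}$ such that, within distance $10$ of $x$, the centers are exactly the points of $V_a$.
\end{lemma}

\begin{proof}
Let $v$ be a center and let $\{i,j,k\}=\{1,2,3\}$. The point $v+h_i-h_k$ is not a center, since its tile and the tile of $v$ share the site $v-h_k$. The site $v+2h_i\in L_0$ can only be covered from $v+3h_i$ or from one of the two points $v+2h_i+h_j=v+h_i-h_k$. So if it is covered, then $v+3h_i$ is a center. Since $-h_i=h_j+h_k$, all the points $v\pm3h_i$ are centers, provided that the sites of $L_0$ within distance $5$ of $v$ are covered.

There is a center $v$ within distance $2$ of $x$. Iterating the previous step shows that all points of $v+3\Z^2$ within distance $12$ of $x$ are centers. Their tiles cover $L_0$ within distance $11$ of $x$, so there is no other center within distance $10$.
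\end{proof}

Put $R=\max\{r,20\}$, and let $\overline D$ be the set of sites within distance $R$ of $D$. Every $x\notin\overline D$ has a \emph{phase} $a$, given by Lemma~\ref{lem:rigid}. Two such sites at distance at most $2$ have the same phase. A site $x\notin\overline D$ outside
\[
Q^-=[-\ell+5,\ell-5]^2
\]
has a virtual center within distance $10$, and therefore has phase $b$.

A \emph{contour} is a maximal $1$-connected subset $\Gamma$ of $\overline D$. Each defect lies in one contour, and so does $T$ if $A'=A\setminus T$. Components of complements are taken with respect to nearest-neighbor edges. We use two standard facts about boundaries in $\Z^2$; see \cite{Tim13}.
\begin{itemize}
\item If $\Gamma$ is finite and $1$-connected and $I$ is a component of $\Z^2\setminus\Gamma$, then the set $\partial I$ of sites of $I$ at distance $1$ from $\Gamma$ is connected.
\item The exterior nearest-neighbor boundary of a finite connected set is $1$-connected.
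\end{itemize}
For a contour $\Gamma$, the set $\partial I$ avoids $\overline D$. By the first fact, its sites have a common phase, which we call the \emph{label} of $I$. A \emph{marked contour} consists of $\Gamma$, the defects contained in it, and the labels of the components of its complement. Let $w(\Gamma)$ be the product of the weights of these defects.

\subsection{Erasing a contour}

\begin{lemma}\label{lem:erase}
Fix a marked contour $\Gamma$, and assume that $T\subset\Gamma$ if $A'=A\setminus T$. The total weight of the configurations for $A'$ that have this marked contour is at most $w(\Gamma)Z(A)$.
\end{lemma}

\begin{proof}
Let $e$ be the label of the infinite component of $\Z^2\setminus\Gamma$, and let $W_a$ be the union of the components with label $a$. Choose $z_a\in\{0,\pm(1,-1)\}\subset L_0$ with $V_a+z_a=V_e$, so that $z_e=0$.

\medskip\noindent
\textit{1. Geometry.}
We claim that
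\begin{equation}\label{eq:inside}
W_a\subset Q^-\qquad\text{for }a\ne e.
\end{equation}
If $e=b$, then every component $I\subset W_a$ is finite and $\partial I\subset Q^-$, so $I\subset Q^-$. If $e\ne b$, then the boundary of the infinite component lies in $Q^-$. In that case $\Gamma$ and all finite components lie in $Q^-$. This proves \eqref{eq:inside}.

Next, suppose that a $3\times3$ square meets both $W_a$ and its complement. A nearest-neighbor path in the square from $W_a$ to its complement passes through $\partial I$ for some component $I\subset W_a$. The square thus contains a site of phase $a$. Consequently it meets no defect, and the centers in it are the points of $V_a$. It also follows that no such square meets two different sets $W_a$. Hence the sets $W_a+z_a$ are disjoint.

\medskip\noindent
\textit{2. The new configuration.}
Delete the defects in $\Gamma$. Every other defect lies in one of the sets $W_a$, because its $R$-neighborhood is connected and avoids $\Gamma$. Translate the defects and the centers in $W_a$ by $z_a$. Outside $\bigcup_a(W_a+z_a)$, declare the points of $V_e$ to be the centers.

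By Step~1, on every $3\times3$ square one of two alternatives holds. Either the square lies in some $W_a+z_a$, and the new centers and defects on it are translates of the old ones. Or it meets no new defect, and the new centers in it are the points of $V_e$.

Conditions (b)--(d) can be checked on such squares. They hold in the second alternative because the tiles of $V_e$ partition $L_0$. In the first alternative they are inherited from the old configuration. Here we use \eqref{eq:inside}, which shows that non-zero translations take place only where $A$ agrees with $L_0$ and there are no virtual centers. For (a), note that no translated set reaches outside $Q$. The filling by $V_e$ reaches outside $Q$ only if $e=b$, in which case it contains the virtual centers. We have therefore obtained a configuration for $A$.

\medskip\noindent
\textit{3. Weights.}
If $A'=A\setminus T$, then the retained defects avoid $T$ before they are translated. By \eqref{eq:inside} and Proposition~\ref{prop:density}(1), each retained defect keeps its weight. The old weight is thus $w(\Gamma)$ times the new one. Given the marked contour, the old defects can be recovered from the new ones, so the map is injective. Summing over the old configurations proves the lemma.
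\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hidden}]
We say that a contour \emph{surrounds} $v_*$ if $v_*$ lies in it or in a finite component of its complement. Consider the marked contours that surround $v_*$ and whose defects have $k\ge1$ sites in total. If $A'=A\setminus T$, consider only those that contain $T$.

These $k$ sites, together with $T$ in the latter case, form a $(2R+1)$-connected set within distance $Ck$ of $v_*$. There are at most $C^k$ such sets. A partition of the $k$ sites into $r$-connected defects is determined by the pairs at distance at most $r$ that lie in the same defect, which leaves at most $2^{Kk}$ choices. The complement of the contour has at most $Ck$ components, so there are at most $3^{Ck}$ choices of labels. By Proposition~\ref{prop:density}(3), the sum of $w(\Gamma)$ over all these marked contours is at most
\begin{equation}\label{eq:sum}
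\sum_{k\ge1}(C\delta)^k\le\frac18,
\end{equation}
provided that $\lambda$ is small.

Let $\pi$ be the fraction of $Z(A)$ that comes from configurations containing the star $S_{v_*}$. Suppose that no contour of a configuration for $A$ surrounds $v_*$. By the second boundary fact, $v_*$ then lies in the infinite component of $\Z^2\setminus\overline D$, and so it has phase $b$. In this case $v_*$ is a center if and only if $b=0$. Lemma~\ref{lem:erase} and \eqref{eq:sum} give
\begin{equation}\label{eq:pi}
\pi\ge\tfrac78\quad\text{if }b=0,\qquad \pi\le\tfrac18\quad\text{if }b=1.
\end{equation}

Replace the star $S_{v_*}$ by its four singletons. This is a weight-preserving bijection from the configurations for $A$ that contain $S_{v_*}$ to the configurations for $A\setminus T$ that contain these singletons. In every other configuration for $A\setminus T$, some defect meets $S_{v_*}$, and this defect lies in the contour containing $T$. By Lemma~\ref{lem:erase} and \eqref{eq:sum}, these other configurations have total weight at most $Z(A)/8$. Hence
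\[
\pi\le\frac{Z(A\setminus T)}{Z(A)}\le\pi+\frac18.
\]
Together with \eqref{eq:pi}, this proves the proposition.
\end{proof}

\end{document}
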